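\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumerate}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\WM}{W_{\rm M}}
\newcommand{\WE}{W_{\rm E}}
\newcommand{\Rs}{R_{\rm s}}
\newcommand{\Es}{E_{\rm s}}
\newcommand{\Cs}{C_{\rm s}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Uncomputability of the Secrecy Exponent of the Wiretap Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

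\begin{abstract}
At rates below the secrecy capacity of a wiretap channel, the information
leaked to the eavesdropper can be made exponentially small in the
block-length. The exponent is known exactly for the standard random coding
ensembles. We study the exponent of the best codes and prove that it is
uncomputable. No algorithm approximates it to within any constant factor, even
for degraded channels with finite alphabets and rational transition
probabilities, at rational rates where the exponent is positive and finite.
Thus, although the secrecy capacity of these channels is a single-letter
concave maximization, their secrecy exponent has no computable
characterization, and no effectively enumerable family of converse bounds stays
within a constant factor of it. The proof reduces the entangled value of a
nonlocal game to the secrecy exponent of a classical channel. Its main analytic
ingredient is a second-order bound on the information conveyed by a weak
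Gaussian channel, valid uniformly over all block-lengths and all finitely
supported inputs.
\end{abstract}

\begin{IEEEkeywords}
Wiretap channel, Secrecy exponent, Channel resolvability, Computability
\end{IEEEkeywords}

\section{Introduction}
In the wiretap channel, the input chosen by Alice reaches Bob through a
discrete memoryless channel $\WM$ and reaches Eve through another one, $\WE$.
Wyner \cite{wyner} and Csisz\'ar and K\"orner \cite{ck78} gave single-letter
formulas for the largest rate $\Cs$ of reliable and secret communication. In
Wyner's original model the channel is \emph{degraded}, meaning that Eve's
output can be simulated from Bob's, and $\Cs$ is the maximum of a concave
function of the input distribution. At every rate below $\Cs$ the leakage can
be made to decay exponentially \cite{csiszar96,hayashi06}. The best speed of
this decay is the secrecy counterpart of the reliability function.

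\begin{definition}\label{def:exp}
A code of block-length $n$ and rate $\Rs$ consists of a stochastic encoder and
a decoder for a message $S$ that is uniform on $M=\lceil e^{n\Rs}\rceil$
values. Let $Z^n$ be Eve's output. The \emph{secrecy exponent} $\Es(\Rs)$ is
the supremum of
\begin{equation}
\liminf_{n\to\infty}-\frac1n\log I(S;Z^n)
\end{equation}
over all sequences of codes of rate $\Rs$ whose maximal probability of error at
Bob tends to zero.
\end{definition}

Lower bounds on $\Es$ were derived by Hayashi \cite{hayashi06,hayashi11} and
by Han, Endo and Sasaki \cite{han}, who point out the lack of matching
converses. Bastani Parizi, Telatar and Merhav \cite{btm} determined the exact
exponents of the i.i.d.\ and constant-composition ensembles, and found that
each ensemble beats the other on some channels. Neither is therefore always the
right one. This leaves the question that motivates all of these bounds: what is
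the exponent of the best code?

\subsection{Contribution and Paper Outline}
We show that this question has no computable answer. From a Turing machine we
construct a degraded wiretap channel and a rate at which $\Es$ is at most a
known number $E_0$ if the machine runs forever, and is at least any prescribed
multiple of $E_0$ if it halts (Theorem~\ref{thm:main}). The exponent is
positive and finite in both cases, and the upper bound applies to all codes.

In our channel Alice sends data together with a jamming sequence $X$. A large
secrecy exponent forces her to guard against all of Eve's outputs, including
the very unlikely ones. We design these outputs so that the jamming is fully
effective only when its distribution is approximately sub-Gaussian, which
confines its covariance $K$ to $0\preceq K\preceq I$. Bob observes $X$ at a very
low signal-to-noise ratio, so Alice can convey a little extra information
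through her choice of jamming distribution. The extra rate is a quadratic
function of $K$. Maximizing that function over all block-lengths is as hard as
approximating the entangled value of a nonlocal game, which is impossible by
the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and
Yuen \cite{mip}.

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:matrix} bounds the
extra rate by a matrix problem and states that this problem is undecidable; the
latter fact is proved in the Appendix. Section~\ref{sec:main} presents the main
result and its consequences. Section~\ref{sec:proof} constructs the channel and
proves the achievability and converse parts.

\subsection{Related Work}
Exact random coding exponents are now also known for soft covering in total
variation \cite{yagli} and for quantum soft covering \cite{lqz}. Above the
secrecy capacity, Cheng, Hirche and Tomamichel \cite{cht} characterized the
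strong converse exponent by a regularized R\'enyi quantity. The private
information is non-additive when an output is quantum \cite{tikku}; our
channels are entirely classical.

Undecidability is known for the capacity of channels with memory
\cite{elkouss} and for network coding \cite{li}. Boche and Deppe \cite{boche}
showed that the reliability function is not computable as a function of a
channel whose entries are computable real numbers. Here the channel is
memoryless, has a single sender, and is given exactly by rational numbers.

We borrow several tools. Expressing sub-Gaussianity through an information
inequality goes back to Bobkov and G\"otze \cite{bg}. Following the posterior
covariance along a Gaussian channel is the method of stochastic localization
\cite{eldan}, and our use of the Poincar\'e inequality to detect linearity
resembles that in \cite{jb}. The converse changes the channel law in the manner
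of Haroutunian \cite{har}. Spending error probability to improve secrecy
appears in \cite{ysp}, and our correction of the encoder is akin to the passage
from almost to exact bounded independence in \cite{agm}.

\section{Notation}\label{sec:notation}
Logarithms are natural, $h_2$ is the binary entropy, and $I(P,W)$ is the mutual
information across a channel $W$ with input distribution $P$. We write $|x|$
for the Euclidean norm, $|x|_B^2=\langle x,Bx\rangle$, and $\|\cdot\|_{\rm F}$
for the Frobenius norm. Functions of symmetric matrices act on eigenvalues.

A vector $x\in\RR^{dn}$ is a sequence $(x_1,\dots,x_n)$ with $x_i\in\RR^d$. A
$d\times d$ matrix acts on such a vector by acting on each $x_i$, and we use
the same letter for both actions. The $i$th \emph{diagonal block} of a matrix
on $\RR^{dn}$ is its $d\times d$ submatrix belonging to position $i$.

The letter $c$ denotes positive constants that may change from line to line.
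Outside the Appendix they are computable from the matrices $B$ and $L$
introduced next and depend on nothing else. In particular they never depend on
a block-length.

\section{Weak Observations via a Matrix Problem}\label{sec:matrix}
Fix rational symmetric $d\times d$ matrices $B\succ0$ and $L$.

\begin{definition}
For a symmetric matrix $K$ on $\RR^{dn}$ let
\begin{equation}
\Phi(K)=\frac1n\bigl[\tr(BKBK)+\tr(LK)\bigr].
\end{equation}
Let $\Phi^\star\ge0$ be the supremum of $\Phi(K)$ over all $n$ and all
$0\preceq K\preceq I$.
\end{definition}

\begin{definition}
The \emph{sub-Gaussian defect} of a finitely supported random vector $X$ is
\begin{equation}\label{eq:defect}
\Gamma(X)=\sup_O\Bigl\{\E\bigl|\E[X|O]\bigr|^2-2I(X;O)\Bigr\}\ge0,
\end{equation}
where $O$ ranges over all random variables jointly distributed with $X$.
\end{definition}

Let $G_s=\sqrt s\,B^{1/2}X+N$, where $N$ is an independent standard Gaussian
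vector. If $X$ is centered Gaussian with covariance $K\preceq I$, then the left
side of \eqref{eq:key} below is $n\eps^2\Phi(K)/4+O(n\eps^3)$. Our first
theorem says that no other input does appreciably better without paying through
its defect. A Taylor expansion in $\eps$ would not suffice, because $n$ will
tend to infinity while $\eps$ stays fixed.

\begin{theorem}\label{thm:key}
For every $n$ and every finitely supported $X\in\RR^{dn}$,
\begin{equation}\label{eq:moment}
\E|X|^2\le2dn+7\Gamma(X).
\end{equation}
Moreover, for $0<\eps\le1/c$ and $\lambda=\log(1/\eps)$,
\begin{equation}\label{eq:key}
\frac\eps2\E|X|_B^2-I(X;G_\eps)+\frac{\eps^2}4\E\langle X,LX\rangle
\le\frac{n\eps^2}4\bigl(\Phi^\star+c\lambda^{-1/4}\bigr)+\frac{\Gamma(X)}4 .
\end{equation}
\end{theorem}

\begin{IEEEproof}
Write $\Gamma=\Gamma(X)$. Let $\hat X_s$ and $\Sigma_s$ be the conditional mean
and covariance of $X$ given $G_s$, and put $q(s)=\E|\hat X_s|_B^2$. We use the
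standard identities \cite{gsv,pp}
\begin{equation}\label{eq:immse}
I(X;G_s)=\frac s2\E|X|_B^2-\frac12\int_0^sq(t)\,dt,\qquad
q'(s)=\E\tr(B\Sigma_sB\Sigma_s),
\end{equation}
and the fact that the Jacobian of $\hat X_s$ with respect to $G_s$ is
$\sqrt s\,\Sigma_sB^{1/2}$.

\emph{Step 1: Large eigenvalues have small trace.}
Let $\psi(t)=t-1-\log t$ for $t>1$ and $\psi(t)=0$ otherwise. Given $G_s$, for
each eigenvalue $t>1$ of $\Sigma_s$, observe the corresponding component of $X$
multiplied by $\sqrt{1-1/t}$ in fresh standard Gaussian noise. These
observations carry at most $\frac12\sum\log t$ nats. Linear estimation from
them reduces the mean squared error by $\sum(t-1)$, and optimal estimation does
at least as well. Hence \eqref{eq:defect} gives
\begin{equation}\label{eq:water}
\E|\hat X_s|^2+\E\tr\psi(\Sigma_s)\le2I(X;G_s)+\Gamma .
\end{equation}
We have $\psi(t)\ge t/7$ for $t\ge2$ and $\psi(t)\ge(t-1)^2/4$ on $[1,2]$.
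Taking $s=0$ proves \eqref{eq:moment}. Then \eqref{eq:immse} and
\eqref{eq:water} give
\begin{equation}\label{eq:q}
q(s)+\E\tr\psi(\Sigma_s)\le c(sn+\Gamma),\qquad 0\le s\le1 .
\end{equation}
The left side of \eqref{eq:key} is thus at most $c\eps^2n+c\eps\Gamma$. This is
at most $\Gamma/4$ unless $\Gamma\le c\eps^2n$, which we assume from now on. In
particular, the right side of \eqref{eq:q} is at most $csn$ for
$s\ge\eps^{3/2}$.

\emph{Step 2: Independent estimates are almost orthogonal.}
Let $G_s'$ be a copy of $G_s$ that is conditionally independent of it given
$X$, with associated $\hat X_s'$ and $\Sigma_s'$. Put
\[
g(s)=\E\langle\hat X_s,B\hat X_s'\rangle=\E\bigl|\E[\hat X_s|X]\bigr|_B^2 .
\]
Let $s$ lie in $\mathcal I=[\eps^{3/2},2\sqrt\eps]$. The pair $(G_s,G_s')$ is
statistically equivalent to $G_{2s}$, so by \eqref{eq:immse} and \eqref{eq:q},
\[
I(G_s;G_s')=2I(X;G_s)-I(X;G_{2s})\le cs^2n .
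\]
Generate $O$ from $G_s$ alone, using the conditional law of $G_s'$ given $G_s$.
Then $I(X;O)\le cs^2n$, and so $\E|\E[X|O]|^2\le c(s^2+\eps^2)n$. Write
$\hat X_s=\chi(G_s)$. Since $X-G_s-O$ is a Markov chain,
$\E\langle X,B\chi(O)\rangle=\E\langle\chi(G_s),B\chi(O)\rangle=g(s)$. Also
$\E|\chi(O)|_B^2=q(s)$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq:g}
g(s)\le cn\sqrt{s(s^2+\eps^2)}\le c\eps^{1/4}sn,\qquad s\in\mathcal I .
\end{equation}

\emph{Step 3: At some scale the estimator is almost linear.}
Given $X$, expand $B^{1/2}\hat X_s$ in Hermite polynomials of $N$. Let $w_j$ be
the expected squared norm of the part of degree $j$, and let
$\bar\Sigma_s=\E[\Sigma_s|X]$. Then $q(s)=\sum_jw_j$ and $g(s)=w_0$. The
formula for the Jacobian gives $sq'(s)=\sum_jjw_j$ and
$s\,\E\|B^{1/2}(\Sigma_s-\bar\Sigma_s)B^{1/2}\|_{\rm F}^2=\sum_{j\ge2}jw_j$.
With $u(s)=q(s)/s$ we obtain
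\begin{equation}\label{eq:r}
r(s):=q'(s)-u(s)+\frac{g(s)}s=\frac1s\sum_{j\ge2}(j-1)w_j
\ge\frac1c\E\|\Sigma_s-\bar\Sigma_s\|_{\rm F}^2 .
\end{equation}
Now $su'(s)=r(s)-g(s)/s$, and $\int_{\mathcal I}g(s)s^{-2}ds\le cn/\lambda$ by
\eqref{eq:g}. As $0\le u\le cn$ on $\mathcal I$, it follows that
$\int_{\mathcal I}r(s)\,ds/s\le cn$. Since $r\ge0$, it also follows that
\begin{equation}\label{eq:mono}
u(t)\le u(s)+cn/\lambda\le q'(s)+cn/\lambda
\qquad\text{for $t\le s$ in $\mathcal I$}.
\end{equation}
The interval $[\eps,\sqrt\eps]$ has measure $\lambda/2$ under $ds/s$. It
therefore contains a point $s$ with
$r(s)+\int_s^{2s}r(t)\,dt/t\le cn/\lambda$. Fix this $s$ and drop it from the
subscripts. We have $u(2s)-u(s)\le cn/\lambda$. Thus
$\Delta=\E[X|G,G']-\hat X-\hat X'$ satisfies
\begin{equation}\label{eq:add}
\E|\Delta|_B^2=q(2s)-2q(s)+2g(s)\le csn/\lambda,
\end{equation}
and \eqref{eq:r} gives
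\begin{equation}\label{eq:stable}
\E\|\Sigma'-\bar\Sigma\|_{\rm F}^2\le cn/\lambda .
\end{equation}

\emph{Step 4: Large eigenvalues have small Frobenius norm.}
Let $\Pi$ project onto the eigenvectors of $\Sigma'$ with eigenvalues above
$2$. By \eqref{eq:q}, $\E|\Pi(X-\hat X')|^2=\E\tr(\Pi\Sigma')\le csn$. Since
$\Pi$ is a function of $G'$,
\begin{align*}
\E|\Pi\hat X|^2
&=\E\langle\hat X,\Pi(X-\hat X')\rangle-\E\langle\hat X,\Pi\Delta\rangle\\
&=\E\bigl\langle\E[\hat X|X],\Pi(X-\hat X')\bigr\rangle
-\E\langle\hat X,\Pi\Delta\rangle\le csn\lambda^{-1/2},
\end{align*}
where we used \eqref{eq:q}, \eqref{eq:g} and \eqref{eq:add}. On the other hand,
conditioning on $(X,G')$ and keeping only the Hermite part of degree one gives
$\E|\Pi\hat X|^2\ge s\,\E\|\Pi\bar\Sigma B^{1/2}\|_{\rm F}^2$. Together with
\eqref{eq:stable}, this shows
$\E\|\Pi\Sigma'\|_{\rm F}^2\le cn\lambda^{-1/2}$.

\emph{Step 5: Conclusion.}
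Let $K=\min(\Sigma',1)$, so that $0\preceq K\preceq I$. Step~4 controls the
eigenvalues of $\Sigma'$ above $2$, and \eqref{eq:q} controls those in $[1,2]$.
Hence $\E\|\Sigma'-K\|_{\rm F}^2\le cn\lambda^{-1/2}$. Because
$\E\langle X,LX\rangle=\E\tr(L\Sigma')+\E\langle\hat X',L\hat X'\rangle$, we get
\[
q'(s)+\E\langle X,LX\rangle\le n\,\E\Phi(K)+cn\lambda^{-1/4}
\le n\Phi^\star+cn\lambda^{-1/4}.
\]
Finally, using \eqref{eq:q} for $t<\eps^{3/2}$ and \eqref{eq:mono} for larger
$t$,
\[
\frac12\int_0^\eps q(t)\,dt\le c\eps^3n+\frac{\eps^2}4\bigl(q'(s)+cn/\lambda\bigr).
\]
The last two displays and \eqref{eq:immse} prove \eqref{eq:key}.
\end{IEEEproof}

Although $\Phi$ has only one quadratic term, its supremum cannot be computed.

\begin{theorem}\label{thm:matrix}
There is an algorithm that maps a Turing machine $\TM$ to rational symmetric
matrices $B\succ0$, $L$ and $0\preceq K_0\preceq I$ of a common size $d$, and
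to rational numbers $\varphi$ and $\delta>0$, with the following properties.
\begin{enumerate}[(i)]
\item If $\TM$ halts, then for some $n_0$ there is an orthogonal projection $K$
on $\RR^{dn_0}$ with $\Phi(K)=\varphi$, all of whose diagonal blocks equal
$K_0$.
\item If $\TM$ does not halt, then $\Phi^\star\le\varphi-\delta$.
\end{enumerate}
\end{theorem}
Theorem~\ref{thm:matrix} is proved in the Appendix.

\section{Uncomputability of the Secrecy Exponent}\label{sec:main}
\subsection{Main Result}
\begin{theorem}\label{thm:main}
There is an algorithm that, given a Turing machine $\TM$ and an integer
$F\ge2$, outputs a degraded wiretap channel with finite alphabets and rational
transition probabilities, a rational rate $0<\Rs<\Cs$, and an integer
$E_0\ge1$, such that
\begin{enumerate}[(i)]
\item if $\TM$ halts, then $FE_0\le\Es(\Rs)<\infty$;
\item if $\TM$ does not halt, then $0<\Es(\Rs)\le E_0$.
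\end{enumerate}
\end{theorem}

\subsection{Consequences}
Call a rational degraded channel together with a rational rate an
\emph{instance} if $0<\Es(\Rs)<\infty$.

\begin{corollary}\label{cor}
Let $\alpha\ge1$ be any constant.
\begin{enumerate}[(i)]
\item No algorithm lists, for every instance, rational upper bounds on
$\Es(\Rs)$ whose infimum is at most $\alpha\Es(\Rs)+\alpha$.
\item No algorithm approximates $\Es(\Rs)$ on every instance to within a factor
$\alpha$, or to within an additive error $\alpha$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
Take $F>2\alpha$ in Theorem~\ref{thm:main}. An algorithm as in (i) would list a
bound below $FE_0$ if and only if $\TM$ does not halt. The non-halting machines
would then be recursively enumerable, which they are not. An algorithm as in
(ii) would provide one as in (i) with a larger $\alpha$.
\end{IEEEproof}

Part (ii) rules out every formula that can be evaluated numerically, such as an
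optimization of information quantities over auxiliary variables of computably
bounded cardinality. Part (i) also rules out convergent hierarchies of
computable converse bounds, even with no guarantee on their speed of
convergence.

\begin{remark}
The theorem is insensitive to the details of Definition~\ref{def:exp}. The
achievability proof bounds the leakage for every message distribution, and the
converse needs only a vanishing average error probability. Both proofs apply
with total variation in place of mutual information. In
\cite[Definition~1]{btm} the encoder picks uniformly from a sub-code of a
given rate $R$. If sub-codes may contain repeated words, as they do in the
random ensembles, the theorem holds in that model for every
$R\ge FE_0+\log|\cA|$, where $\cA$ is the input alphabet. Indeed, rounding our
encoder to multiples of $1/\lfloor e^{nR}\rfloor$ changes it by at most
$|\cA|^n/\lfloor e^{nR}\rfloor$ in $\ell_1$ distance.
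\end{remark}

\begin{remark}
The result does not exploit a discontinuity in Eve's channel. That channel has
the form $(1-\eta)W_0+\eta W'$ with $\eta>0$, and the bounds $\Es\ge FE_0$ and
$\Es\le E_0$ remain valid when $W'$ is replaced by an arbitrary channel.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\subsection{Preliminaries}
Take $B,L,K_0,\varphi,\delta$ from Theorem~\ref{thm:matrix}. Let $\eps>0$ be
rational and so small that
\begin{equation}\label{eq:eps}
c\,(\log(1/\eps))^{-1/4}<\min\{\delta,1\},\qquad
\eps^2(c+|\varphi|+\delta)<1,
\end{equation}
for a sufficiently large constant $c$. Put $\xi=\eps^3$,
$b=\tr(BK_0BK_0)$, and, for $x,\theta\in\RR^d$,
\begin{equation}
\ell(x)=\tfrac14\langle x,(L+2BK_0B)x\rangle,\qquad
f_\theta(x)=\exp\bigl(\langle\theta,x\rangle-\tfrac12|\theta|^2-\eps^2\ell(x)\bigr).
\end{equation}
Let $W_{\rm G}$ be the Gaussian channel $x\mapsto\sqrt\eps B^{1/2}x+N$ on
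$\RR^d$. We first replace its input and output by finite sets.

Let $\cX=h\ZZ^d\cap[-a,a]^d$, where $a$ and $1/h$ are positive integers. Let
$[x]\in\cX$ be obtained by clipping each coordinate of $x$ to $[-a,a]$ and
rounding to the grid. For $X_0\sim\mathcal N(0,K_0)$, let $P$ be the law of
$[X_0]$. Choose $a$ and $h$ so that
\begin{equation}\label{eq:grid}
dah<\xi,\qquad\E\bigl|[X_0]-X_0\bigr|^2<\xi^2,\qquad
I(P,W_{\rm G})>\tfrac12\log\det(I+\eps BK_0)-\xi .
\end{equation}
Such a choice exists by lower semicontinuity of mutual information. It can be
found by search, since the quantities involved are computable.

\begin{lemma}\label{lem:quant}
One can compute a rational channel $\hat W$ from $\cX$ to a finite set such
that $|I(\mu,\hat W^n)-I(\mu,W_{\rm G}^n)|\le n\xi$ for all $n$ and all
distributions $\mu$ on $\cX^n$.
\end{lemma}
\begin{IEEEproof}
Let $n=1$. Along refining finite quantizations of the output, the mutual
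information increases to $I(\mu,W_{\rm G})$, uniformly in $\mu$ by Dini's
theorem. By continuity some rational channel satisfies the bound strictly. The
largest discrepancy over the simplex is computable, so a search finds one. For
general $n$, exchange the channels one position at a time. Each exchange alters
the mutual information by an average of single-letter discrepancies, evaluated
at the conditional law of that position's input given the other outputs.
\end{IEEEproof}

\subsection{The Channel}
Choose the following parameters in order, all of them rational.
\begin{enumerate}[1)]
\item Take $0<\beta\le1/2$ with $\beta\log|\cX|\le\xi$.
\item Take $\kappa\in(0,1)$ and, for $\theta,x\in\cX$, numbers $Q(\theta|x)$
within a factor $e^{\xi}$ of $\kappa f_\theta(x)$, with
$\sum_{\theta\in\cX}Q(\theta|x)\le\beta/2$ for all $x$.
\item Take an integer $k>|\cX|$ with
$1/(k-|\cX|)\le\min_x\kappa f_0(x)$ and
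$\frac12\log(k-|\cX|)\ge\log(1/\kappa)+2$. Identify $\cX$ with a subset of
$\ZZ_k$ and call the other elements \emph{fillers}. Extend $Q(\cdot|x)$ to a
distribution on $\ZZ_k$ by dividing the remaining mass equally among the
fillers.
\item Take an integer $m\ge2$ with $(\log k)/m\le\xi$ and $mk^{2-m}\le\xi$.
\end{enumerate}
The input alphabet is the disjoint union
\[
\cA=(\ZZ_k^m\times\cX)\cup\cD,\qquad\cD=\{1,\dots,m\}\times\ZZ_k .
\]
We call $(v,x)\in\ZZ_k^m\times\cX$ a \emph{data letter} and an element of $\cD$
a \emph{dummy letter}. Define a channel $W_0\colon\cA\to\cD$ as follows. It
returns a dummy letter unchanged. On a data letter $(v,x)$ it returns
$(J,v_J+\theta)$, where $J$ is uniform on $\{1,\dots,m\}$, $\theta$ is
independent of $J$ with law $Q(\cdot|x)$, and the sum is taken in $\ZZ_k$.
\begin{enumerate}[1)]
\setcounter{enumi}{4}
\item Take an integer $E_0\ge\log(2/w_0)$, where $w_0$ is the smallest positive
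entry of $W_0$.
\item Take $0<\gamma\le1/2$ with $2h_2(\gamma)+2\gamma\log|\cA|\le\xi/2$.
\item Take $0<\eta\le\frac12\min\{\beta,\xi,1/(m\log k)\}$ with
$\gamma\log\frac1{2\eta}-\log2\ge FE_0$.
\end{enumerate}

\emph{Eve} receives the output of $W_0$ with probability $1-\eta$, and a marked
copy of the input letter with probability $\eta$. \emph{Bob} receives dummy
letters unchanged. On a data letter $(v,x)$ he receives $(v,\hat G,X')$, where
$\hat G\sim\hat W(\cdot|x)$ and, independently, $X'$ equals $x$ with
probability $\beta$ and is erased otherwise. The rate $\Rs$ is any rational
number with
\begin{equation}\label{eq:rate}
\Bigl|\Rs-R_0-\frac{\eps^2}4\Bigl(b+\varphi-\frac\delta2\Bigr)\Bigr|\le\xi,
\qquad R_0=(m-1)\log k+\log\frac1\kappa .
\end{equation}

The channel is degraded. When $X'$ is erased, Bob outputs $(J,v_J+\theta)$ with
$\theta$ a uniform filler. Since $(1-\eta)(1-\beta/2)\ge1-\beta$, the law
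$\WE(\cdot|v,x)$ dominates $1-\beta$ times the law of this output. In all other
cases Bob knows the input and can supply the remaining part of $\WE$.

With $x=0$ and $v$ uniform, Bob's information is $m\log k$ and Eve's is at most
$\log k-H(Q(\cdot|0))+\eta m\log k$. By 3) and 7), $\Cs\ge R_0+3/2$. Since
$|\Rs-R_0|\le1<R_0$, we have $0<\Rs<\Cs$, and hence $\Es(\Rs)>0$
\cite{csiszar96,hayashi06}. With probability $\eta^n$ Eve sees the entire
input, so $\Es(\Rs)\le\log(1/\eta)<\infty$. It remains to prove the two bounds
involving $E_0$.

\subsection{Achievability}
Suppose that $\TM$ halts, and let $K$ and $n_0$ be as in
Theorem~\ref{thm:matrix}(i).

\subsubsection{The jamming distribution}
Let $\tilde X=KN_0$ with $N_0$ standard Gaussian in $\RR^{dn_0}$, and let $\mu$
be the law of $X=([\tilde X_1],\dots,[\tilde X_{n_0}])$. Each $X_i$ has law
$P$. Before rounding, the inner product of $\theta$ with the clipped vector is
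an odd, $|\theta|$-Lipschitz function of $N_0$. Gaussian concentration
\cite[Theorem~5.5]{blm} and \eqref{eq:grid} give
\begin{equation}\label{eq:subg}
\E\exp\bigl(\langle\theta,X\rangle-\tfrac12|\theta|^2\bigr)\le e^{n_0\xi},
\qquad\theta\in\cX^{n_0}.
\end{equation}
By \eqref{eq:grid}, $\E XX^{\mathsf T}$ is within $cn_0\xi$ of $K$ in trace
norm. Gaussian inputs maximize the mutual information for a given second moment
matrix, so $I(\mu,W_{\rm G}^{n_0})\le\frac12\log\det(I+\eps BK)+cn_0\xi$. Put
\[
I_0=I(P,\hat W)-\frac1{n_0}I(\mu,\hat W^{n_0}),\qquad\bar\ell=\E\ell(X_1).
\]
Apply Lemma~\ref{lem:quant} and \eqref{eq:grid}, and expand both
log-determinants to second order. The first-order terms cancel, because the
diagonal blocks of $K$ equal $K_0$. This gives
$I_0\ge\frac{\eps^2}4(\frac1{n_0}\tr(BKBK)-b)-c\xi$. Also
$\bar\ell\ge\frac14(\frac1{n_0}\tr(LK)+2b)-c\xi$. Hence
\begin{equation}\label{eq:gain}
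I_0+\eps^2\bar\ell\ge\frac{\eps^2}4(b+\varphi)-c\xi .
\end{equation}

Let $n$ be a large multiple of $n_0$. Let $\mu_n$ be the product $\mu^{n/n_0}$
conditioned on $\sum_i\ell(x_i)\ge n(\bar\ell-\xi)$, an event whose probability
tends to one. A \emph{label} is a pair $(v,\pi)$ with $v\in(\ZZ_k^m)^n$ and
$\pi$ a permutation of the $n$ positions. It stands for the input distribution
$\nu_{v,\pi}$ that sends $v$ together with a sample of $\mu_n$ permuted by
$\pi$. We view channels as linear maps on measures. Every filler has
probability at most $\kappa f_0(x)$ under $Q(\cdot|x)$, so \eqref{eq:subg}
implies
\begin{equation}\label{eq:peak}
\max_z\,(W_0^n\nu_{v,\pi})(z)\le
p_n:=2(\kappa/m)^n\exp\bigl(-n\eps^2\bar\ell+3n\xi\bigr).
\end{equation}

\subsubsection{The random code}
Take $\lceil e^{n(\Rs+\xi)}\rceil$ messages. Give each of them
$M'=\lceil e^{nR'}\rceil$ independent uniform labels, where
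\[
R'=\log(k\kappa)-\eps^2\bar\ell+7\xi .
\]
Let $\nu_s$ be the average of $\nu_{v,\pi}$ over the labels of message $s$, and
let $\bar\nu=\E\nu_s$.

Let $H_0$ be the output entropy per letter of $\hat W^{n_0}$ under $\mu$. The
output entropy of $\hat W$ under $P$ is then $H_0+I_0$. Let $P_\pi$ be the
output law of $\hat W^n$ under $\mu^{n/n_0}$ permuted by $\pi$. Bob looks for a
unique label that has the received $v$ and satisfies
$P_\pi(\hat G^n)\ge e^{-n(H_0+\xi)}$. By the law of large numbers, with
probability tending to one the true label passes this test and the type class
of $\hat G^n$ has at least $e^{n(H_0+I_0-\xi)}$ elements. The average of
$P_\pi$ over $\pi$ is constant on type classes. By Markov's inequality, any
other label then passes with probability at most $k^{-mn}e^{-n(I_0-2\xi)}$.
Equations \eqref{eq:eps}, \eqref{eq:rate} and \eqref{eq:gain} give
\[
\Rs+\xi+R'\le m\log k+I_0-\eps^2\delta/8+c\xi<m\log k+I_0-2\xi .
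\]
Thus the expected average error probability of the encoder $s\mapsto\nu_s$
tends to zero.

\subsubsection{Correcting the encoder}
Since $\cD\subset\cA$, we may regard $W_0$ as a stochastic map $T$ from $\cA$
to itself. It replaces a letter by a random dummy letter with the same effect
under $W_0$. For $\mathcal J\subseteq\{1,\dots,n\}$, let $T_{\mathcal J}$ apply
$T$ outside $\mathcal J$ and the identity on $\mathcal J$.

Let $|\mathcal J|\le\gamma n$ and fix a word $y\in\cA^n$. By \eqref{eq:peak},
$(T_{\mathcal J}\nu_{v,\pi})(y)$ lies in $[0,|\cD|^{\gamma n}p_n]$. Its mean
over a random label is at most $|\cD|^{-(1-\gamma)n}$, because a uniform $v$
makes the outputs of $W_0$ independent and uniform. Put
$\sigma_s=\nu_s-\bar\nu$. Bernstein's inequality shows that
\begin{equation}\label{eq:conc}
\bigl|(T_{\mathcal J}\sigma_s)(y)\bigr|\le|\cD|^{-n}e^{-n\xi}
\end{equation}
fails with probability at most
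\[
2\exp\Bigl(-\frac{M'|\cD|^{-(1+2\gamma)n}e^{-2n\xi}}{3p_n}\Bigr)
\le2\exp\bigl(-e^{n\xi}/6\bigr).
\]
There are only exponentially many triples $(s,\mathcal J,y)$. We can therefore
fix codes with vanishing average error for which \eqref{eq:conc} always holds.

Expand the identity as $(T+(I-T))^{\otimes n}$ and keep the terms of low order:
\[
\Lambda=\sum_{|\mathcal J|\le\gamma n}
(I-T)^{\otimes\mathcal J}\otimes T^{\otimes\mathcal J^c}.
\]
Let $\omega$ be the uniform distribution on the words with at most $\gamma n$
data letters. There are at most $e^{nh_2(\gamma)}|\cA|^{\gamma n}|\cD|^n$ such
words. The signed measure $\Lambda\sigma_s$ is supported on them and has total
mass zero. Moreover, $\Lambda$ is a signed sum of at most
$e^{nh_2(\gamma)}2^{\gamma n}$ maps $T_{\mathcal J}$ with
$|\mathcal J|\le\gamma n$. By \eqref{eq:conc} and the choice of $\gamma$,
$|\Lambda\sigma_s|\le e^{-n\xi/2}\omega$ pointwise. For large $n$, therefore,
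\begin{equation}
P_s=\Bigl(1-\frac1n\Bigr)(\nu_s-\Lambda\sigma_s)+\frac1n\,\omega
\end{equation}
is a probability distribution. This is our encoder. It is within $3/n$ of
$\nu_s$ in $\ell_1$ distance, so the average error still vanishes.

The distribution $\bar P=(1-\frac1n)\bar\nu+\frac1n\omega$ does not depend on
$s$, and $P_s-\bar P=(1-\frac1n)(I-\Lambda)\sigma_s$. Since $W_0(I-T)=0$, the
map $\WE(I-T)$ has $\ell_1$ operator norm at most $2\eta$. Each of the at most
$2^n$ terms of $I-\Lambda$ has more than $\gamma n$ factors $I-T$. Hence, for
every $s$,
\begin{equation}
\|\WE^nP_s-\WE^n\bar P\|_1\le2^{n+1}(2\eta)^{\gamma n}\le2e^{-nFE_0}.
\end{equation}
By continuity of entropy \cite[Lemma~2.7]{ckbook},
$I(S;Z^n)=O(ne^{-nFE_0})$ for every message distribution. Discard the worse
half of the messages, so that the maximal error vanishes, and handle other
block-lengths by padding with a fixed letter. The spare rate $\xi$ covers both
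losses. Thus $\Es(\Rs)\ge FE_0$.

\subsection{Converse}
Suppose that a sequence of codes of rate $\Rs$ has vanishing average error and
an exponent greater than $E_0$. We show that $\Phi^\star>\varphi-\delta$, so
that $\TM$ halts.

\subsubsection{A change of channel}
Let $A^n$ be the input and $p(s,z)$ the joint law of $(S,Z^n)$. Call $(s,z)$
\emph{revealing} if $p(s,z)>2p(z)/M$. The function $t\log t-t+1$ is
nonnegative, and is at least $t/6$ for $t\ge2$. Hence the revealing pairs have
probability at most $6I(S;Z^n)$.

Call $(s,a^n)$ \emph{exposed} if some $z$ with $W_0^n(z|a^n)>0$ makes $(s,z)$
revealing. Any such $z$ has $\WE^n(z|a^n)\ge e^{-nE_0}$. The exposed pairs thus
have probability at most $6e^{nE_0}I(S;Z^n)$, which tends to zero. From now on
we condition $(S,A^n)$ on not being exposed. Bob's error probability still
vanishes. Let $\tilde p(s,z)$ be the resulting law of the message and Eve's
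output; for large $n$ it is at most $2p(s,z)$.

Let $\tilde Z$ be \emph{any} random word, jointly distributed with $(S,A^n)$,
such that $W_0^n(\tilde Z|A^n)>0$. Then $(S,\tilde Z)$ is never revealing, and
so
\[
\E\log\tilde p(S,\tilde Z)\le\log(4/M)+\E\log p(\tilde Z)
\le\log(4/M)-H(\tilde Z).
\]
Let $D=D(P_{\tilde Z|SA^n}\|\WE^n|P_{SA^n})$. By data processing,
$-H(S,\tilde Z)-\E\log\tilde p(S,\tilde Z)\le D$. Therefore
\begin{equation}\label{eq:tilt}
\log(M/4)\le H(S|\tilde Z)+D .
\end{equation}

\subsubsection{Choosing the new channel}
Describe $A^n$ by three sequences $V$, $X$ and $\Omega$. At a data position,
$(V_i,X_i)=A_i$ and $\Omega_i=*$. At a dummy position, $V_i=0$, $X_i=0$ and
$\Omega_i=A_i$. Put $U=(S,V,\Omega)$, and let $n_{\rm d}$ be the expected
number of dummy positions.

Let $\theta\in\cX^n$ be jointly distributed with $(U,X)$ and equal to zero at
the dummy positions. Let $J_1,\dots,J_n$ be uniform on $\{1,\dots,m\}$ and
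independent of everything else, and write $V_J=(V_{i,J_i})_{i\le n}$. Set
$\tilde Z_i=(J_i,V_{i,J_i}+\theta_i)$ at data positions and $\tilde Z_i=A_i$ at
dummy positions. The chain rule, in which the entropy of the indices $J_i$
cancels, gives
\begin{align}
H(S|\tilde Z)&\le H(\Omega)+H(S,V|\tilde Z,\Omega)\nonumber\\
&=H(\Omega)+H(S|V,\Omega)+H(V|\Omega)+H(\theta|U)-H(\tilde Z|J,\Omega).
\label{eq:chain}
\end{align}
Each entry of $V$ is selected by $J$ with probability $1/m$. By Shearer's
inequality,
\[
H(\tilde Z|J,\Omega)\ge H(V_J|J,\Omega,\theta)\ge\frac1mH(V|\Omega,\theta)
\ge\frac1mH(V|\Omega)-n\xi .
\]
We also have $H(V|\Omega)\le(n-n_{\rm d})m\log k$. Gibbs' inequality at each
position gives
\[
H(\Omega)-n_{\rm d}(m-1)\log k\le n\log(1+mk^{2-m})\le n\xi .
\]
Substituting these bounds into \eqref{eq:chain} yields
\begin{equation}\label{eq:equiv}
H(S|\tilde Z)\le H(S|V,\Omega)+H(\theta|U)+n(m-1)\log k+2n\xi .
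\end{equation}
Next, $\WE\ge(1-\eta)W_0$. Adding the nonnegative terms $-\log Q(\theta_i|X_i)$
at the dummy positions, we find
\begin{equation}\label{eq:cost}
D\le-H(\theta|U,X)+n\log\frac1\kappa
-\E\Bigl[\langle\theta,X\rangle-\frac12|\theta|^2\Bigr]
+\eps^2\sum_i\E\ell(X_i)+2n\xi .
\end{equation}

Let $\Gamma_u$ be the sub-Gaussian defect of $X$ given $U=u$. For each $u$,
choose $O$ attaining $\Gamma_u$ to within $n\xi$. Let $\theta$ be the grid
point nearest to $\check X=\E[X|U,O]$; it vanishes at the dummy positions. Then
$I(X;\theta|U)\le I(X;O|U)$ and, by \eqref{eq:grid},
\[
\E\Bigl[\langle\theta,X\rangle-\frac12|\theta|^2\Bigr]
=\frac12\E|\check X|^2-\frac12\E|\check X-\theta|^2
\ge\frac12\E|\check X|^2-n\xi .
\]
Combining this with \eqref{eq:tilt}, \eqref{eq:equiv} and \eqref{eq:cost} gives
\begin{equation}\label{eq:mid}
\log(M/4)\le nR_0+H(S|V,\Omega)+\eps^2\sum_i\E\ell(X_i)
-\frac12\E\Gamma_U+cn\xi .
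\end{equation}

\subsubsection{Bob's information}
Give Bob an independent output of $\hat W(\cdot|0)$ at each dummy position.
Beyond $(V,\Omega)$, he then has the output of $\hat W^n$ on input $X$, and the
symbols $X_i'$. The latter carry at most $n\beta\log|\cX|\le n\xi$ nats. Fano's
inequality and Lemma~\ref{lem:quant} give
\begin{equation}\label{eq:fano}
H(S|V,\Omega)\le I(X;G_\eps)-I(X;G_\eps|U)+3n\xi+o(n).
\end{equation}
We have
$I(X;G_\eps)\le\sum_i\frac12\log\det(I+\eps B\,\E X_iX_i^{\mathsf T})$. Bounding
the concave function $K\mapsto\frac12\log\det(I+\eps BK)$ by its tangent at
$K_0$, and expanding the tangent in $\eps$, we obtain
\begin{equation}\label{eq:tangent}
I(X;G_\eps)\le\frac\eps2\E|X|_B^2+\frac{n\eps^2b}4
-\frac{\eps^2}2\E\langle X,BK_0BX\rangle+c\eps^3\bigl(n+\E|X|^2\bigr).
\end{equation}
By \eqref{eq:moment}, the last term is at most $cn\xi+\frac14\E\Gamma_U$.
Insert \eqref{eq:fano}, \eqref{eq:tangent} and the definition of $\ell$ into
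\eqref{eq:mid}. The terms containing $BK_0B$ cancel, leaving
\begin{align*}
\log M\le{}&nR_0+\frac{n\eps^2b}4+cn\xi+o(n)\\
&+\Bigl[\frac\eps2\E|X|_B^2-I(X;G_\eps|U)
+\frac{\eps^2}4\E\langle X,LX\rangle-\frac14\E\Gamma_U\Bigr].
\end{align*}
Apply Theorem~\ref{thm:key} to each conditional law of $X$ given $U$, divide by
$n$, and let $n\to\infty$:
\[
\Rs\le R_0+\frac{\eps^2}4\Bigl(b+\Phi^\star+c(\log(1/\eps))^{-1/4}\Bigr).
\]
By \eqref{eq:eps} and \eqref{eq:rate}, $\Phi^\star>\varphi-\delta$.
Theorem~\ref{thm:matrix}(ii) now shows that $\TM$ halts. This completes the
proof of Theorem~\ref{thm:main}.\hfill\IEEEQED

\section{Conclusion and Discussion}
The exact ensemble exponents of \cite{btm} cannot be completed to a computable
formula for the best codes, even in Wyner's degraded model and even up to a
constant factor. The proof shows why the exponent differs from the capacity.
The capacity depends only on Eve's typical outputs, and correlation across
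channel uses does not increase it. A large exponent also depends on her rare
outputs. In our channel these constrain the spectrum of the covariance of the
whole input sequence, and the best way to meet the constraint may require
blocks whose length has no computable bound.

Our channels have very large alphabets. The theorem does not preclude exact
results for particular channels, or at rates sufficiently close to the capacity
of a given channel. It also concerns the exponent as a function of the channel:
we have not exhibited a single rational channel and rate whose exponent is an
uncomputable real number. Whether one exists, and whether uncomputability
persists for alphabets of bounded size, are natural next questions.

\appendix[Proof of Theorem~\ref{thm:matrix}]
We work with real matrices on spaces $\RR^r\otimes\RR^n$, and write
$\tau=\frac1n\tr$ and $\|A\|^2=\tau(A^{\mathsf T}A)$. An \emph{involution} is a
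symmetric matrix whose square is $I$. In this appendix the constants $c$ are
computable from $\TM$ and independent of $n$.

We use the main theorem of \cite{mip} in the following form. From $\TM$ one can
compute a two-player game with finitely many questions $x$ and answers $a$. We
take the question sets of the two players to be disjoint. Call a pair
$u=(x,a)$, $u'=(x',a')$ \emph{losing} if $(x,x')$ is asked with positive
probability and $(a,a')$ is then rejected.
\begin{itemize}
\item If $\TM$ halts, there are projective measurements $\{P_{x,a}\}_a$ on one
finite-dimensional space with $P_uP_{u'}=0$ for all losing pairs.
\item If $\TM$ does not halt, every finite-dimensional entangled strategy loses
with probability at least $1/2$.
\end{itemize}
The first item is the perfect projective and consistent strategy of \cite{mip},
restricted to the support of one player's state. Replacing complex entries by
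real $2\times2$ matrices, we may assume that the $P_u$ are real.

\subsection{From Games to Involutions}
For a subspace $\cL$ of the symmetric $r\times r$ matrices, let $D_\cL$ denote
the orthogonal projection of a matrix $D$ onto $\cL\otimes\RR^{n\times n}$.

\begin{lemma}\label{lem:inv}
From $\TM$ one can compute $r$, a rational subspace $\cL$ and a rational
$\zeta>0$ such that the following holds. If $\TM$ halts, then for some $n$
there is an involution $D=D_\cL$ whose $n$ diagonal blocks are zero. Otherwise
$\|D-D_\cL\|\ge\zeta$ for every $n$ and every involution $D$.
\end{lemma}
\begin{IEEEproof}
Introduce variables $A_0$ and $A_u$. Let $\mathbf D(A)$ be the direct sum of
the following matrices:
\begin{align}
&\textstyle\sum_a\sigma_aA_{x,a}
&&\text{for every question $x$ and all signs $\sigma_a=\pm1$},\label{eq:b1}\\
&\begin{pmatrix}A_0-A_{u'}-tA_u&A_{u'}\\A_{u'}&A_0-A_{u'}\end{pmatrix}
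&&\text{for every losing pair $(u,u')$ and $t\in\{0,2\}$}.\label{eq:b2}
\end{align}
Let $\cL$ be the set of values of $\mathbf D(A)$ for scalar variables.

If $\TM$ halts, take $A_0=I$ and $A_u=P_u$. The matrices \eqref{eq:b1} are
involutions. So are the matrices \eqref{eq:b2}, as one sees separately on the
range of $P_u$, the range of $P_{u'}$, and their common orthogonal complement.
Tensoring every variable with
$\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ preserves this
property and makes all diagonal blocks zero.

Conversely, let $D$ be an involution and $\epsilon=\|D-D_\cL\|$. We can write
$D_\cL=\mathbf D(A)$ with symmetric $n\times n$ variables that are fixed linear
combinations of the $n\times n$ submatrices of $D$. Their operator norms are at
most $c$, and $\|\mathbf D(A)^2-I\|\le c\epsilon$. Averaging the squares of
\eqref{eq:b1} over the signs shows that $S_x=\sum_aA_{x,a}^2$ satisfies
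$\|S_x-I\|\le c\epsilon$. Subtracting the upper right entries of the squares of
\eqref{eq:b2} for $t=0$ and $t=2$ shows that $\|A_uA_{u'}\|\le c\epsilon$ for
losing pairs.

Let $N_x=\max(S_x,1)^{-1/2}$. The positive semidefinite matrices
$N_xA_{x,a}^2N_x$ sum to $\min(S_x,1)$. Adding $I-\min(S_x,1)$ to one of them
gives a measurement $\{E_{x,a}\}_a$ with $\|E_u-A_u^2\|\le c\epsilon$. When the
players use these measurements on a maximally entangled state, they give a
losing pair of answers with conditional probability
$\tau(E_uE_{u'})\le\|A_uA_{u'}\|^2+c\epsilon$. If $\TM$ does not halt, it
follows that $c(\epsilon+\epsilon^2)\ge1/2$, which provides $\zeta$.
\end{IEEEproof}

\subsection{From Involutions to a Single Quadratic Term}
For symmetric $D$, the expression $\tau(MDM'^{\mathsf T}D)$ is a symmetric
bilinear form in the $r\times r$ matrices $M$ and $M'$. Matrix units produce
the trace of any product of two $n\times n$ submatrices of $D$. By polarization
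we can therefore compute rational matrices $M_1,\dots,M_J$ and signs $\sigma_j$
such that, for all $n$ and all symmetric $D$,
\begin{equation}\label{eq:polar}
\|D_\cL\|^2=2\sum_{j=1}^J\sigma_j\,\tau(M_jDM_j^{\mathsf T}D).
\end{equation}
We merge these terms into one by forcing a larger matrix to contain many signed
copies of $D$.

\subsubsection{Construction}
Let $p\ge5J$ be a perfect square. The vertices of the $p$-dimensional cube are
the subsets $w$ of $\{1,\dots,p\}$. Following Huang \cite{huang}, define a
signed adjacency matrix of the cube by $T_0=0$ and
$T_i=\bigl(\begin{smallmatrix}T_{i-1}&I\\I&-T_{i-1}\end{smallmatrix}\bigr)$.
Then $T_p^2=pI$, and $T_p$ anticommutes with the parity matrix
$\Theta=\operatorname{diag}((-1)^{|w|})$. Put $d=2^pr$ and
\[
T=\frac3{5\sqrt p}\,T_p\otimes I_r,\qquad K_0=\frac{I+T}2 .
\]
Choose pairwise disjoint sets $w_1,w_1',\dots,w_J,w_J'$ with $|w_j|=2$, and
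with $|w_j'|=2$ if $\sigma_j=1$ and $|w_j'|=3$ otherwise. These vertices are at
mutual distance at least $4$. Partition the vertices into \emph{cells}, namely
the pairs $\{w_j,w_j'\}$ and the remaining singletons. Note that $T$ has no
entries within a cell.

Let $B_0$ equal $3iI$ on the $i$th cell, for $i=1,2,\dotsc$. Let $B_1$ have the
entry $M_j$ at $(w_j,w_j')$, the entry $M_j^{\mathsf T}$ at $(w_j',w_j)$, and
zeros elsewhere. Put $B=B_0+\rho B_1$, where the rational number $\rho>0$ is
small enough that $\rho B_1$ has operator norm at most one; it is restricted
further below. Then $B\succeq I$, and the spectra of $B$ on different cells are
at distance at least one.

For $0\preceq K\preceq I$ on $\RR^{dn}$, put $H=2K-I$ and
\begin{equation}\label{eq:pen}
\Psi(H)=\tau\bigl(B^2(I-H^2)\bigr)+\tfrac12\bigl\|[B,H-T]\bigr\|^2,
\end{equation}
where $[\cdot,\cdot]$ is the commutator. Since
$\frac12\|[B,H]\|^2=\tau(B^2H^2)-\tau(BHBH)$, the only quadratic term of $\Psi$
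is $-\tau(BHBH)$. We can thus compute a rational symmetric $L$ and a rational
$\varphi_0$ such that
\begin{equation}\label{eq:psiphi}
\Psi(2K-I)=4\bigl(\varphi_0-\Phi(K)\bigr)\qquad\text{for all $n$ and $K$}.
\end{equation}
For an involution $D$ we have $\|D\|^2=r$. Hence \eqref{eq:polar} and the
choice of parities give
\begin{equation}\label{eq:copy}
\tfrac12\bigl\|[B_1,\tfrac45\Theta\otimes D]\bigr\|^2
=\psi_0+\tfrac{16}{25}\|D-D_\cL\|^2,\qquad
\psi_0=\tfrac{16}{25}\bigl(\tau(B_1^2)-r\bigr).
\end{equation}
Set $\varphi=\varphi_0-\rho^2\psi_0/4$.

\subsubsection{Proof of (i)}
Take $D$ from Lemma~\ref{lem:inv} and let $H=T+\frac45\Theta\otimes D$. The two
summands anticommute, so $H^2=I$ and $K=(I+H)/2$ is a projection. Its diagonal
blocks equal $K_0$. By \eqref{eq:pen} and \eqref{eq:copy},
$\Psi(H)=\rho^2\psi_0$, that is, $\Phi(K)=\varphi$.

\subsubsection{Proof of (ii)}
Let $-I\preceq H\preceq I$. Let $\Delta$ be the part of $H$ within cells, and
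put $\epsilon^2=\|I-H^2\|^2+\|H-\Delta-T\|^2$. The first term of
\eqref{eq:pen} is at least $\|I-H^2\|^2$. The commutator in \eqref{eq:pen}
splits orthogonally into its parts within and between cells. The separation of
the spectra of $B$ then gives
\begin{equation}\label{eq:lower}
\Psi(H)\ge\tfrac12\epsilon^2+\tfrac12\rho^2\bigl\|[B_1,\Delta]\bigr\|^2 .
\end{equation}

The constants below do not depend on $\rho$. The matrix
\[
(\Delta+T)^2-I=\bigl(\Delta^2-\tfrac{16}{25}I\bigr)+(\Delta T+T\Delta)
\]
has norm at most $c\epsilon$. The first bracket lies within cells and the
second between cells, so each has norm at most $c\epsilon$. Let $\{w,w'\}$ be a
cell with two vertices, and let $z$ be a neighbor of $w$. Then $\{z\}$ is a
cell and $z$ is not adjacent to $w'$. The $(w',z)$ entry of $\Delta T+T\Delta$
is therefore $\Delta_{w'w}T_{wz}$, whence $\|\Delta_{w'w}\|\le c\epsilon$. The
entry at an arbitrary edge $(w,z)$ of the cube now gives
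$\|\Delta_{ww}+\Delta_{zz}\|\le c\epsilon$. As the cube is connected,
$\|\Delta-\Theta\otimes\Delta_{\emptyset\emptyset}\|\le c\epsilon$.

Let $D$ be the involution obtained by replacing the eigenvalues of
$\Delta_{\emptyset\emptyset}$ by their signs, with $\operatorname{sgn}0=1$.
Since $|t-\frac45\operatorname{sgn}t|\le\frac54|t^2-\frac{16}{25}|$, we have
$\|\Delta-\frac45\Theta\otimes D\|\le c\epsilon$. If $\TM$ does not halt, then
Lemma~\ref{lem:inv}, \eqref{eq:copy} and \eqref{eq:lower} yield
\[
\Psi(H)\ge\tfrac12\epsilon^2+\rho^2\bigl(\psi_0+\tfrac{16}{25}\zeta^2-c\epsilon\bigr)
\ge\rho^2\psi_0+\tfrac{16}{25}\rho^2\zeta^2-\tfrac12c^2\rho^4 .
\]
Choose $\rho\le\zeta/(2c)$. Then
$\Psi(H)\ge\rho^2\psi_0+\frac12\rho^2\zeta^2$, and \eqref{eq:psiphi} proves (ii)
with $\delta=\rho^2\zeta^2/8$.\hfill\IEEEQED

\end{document}
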